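\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=20truemm]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\scrO}{\mathscr{O}}
\newcommand{\scrD}{\mathscr{D}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\tame}{\mathrm{tame}}
\newcommand{\fppf}{\mathrm{fppf}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\rmt}{\mathrm{t}}
\newcommand{\Def}{\overset{\mathrm{def}}{=}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
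\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\rk}{rk}

\title[Tame fundamental group schemes determine curves]{The tame fundamental group scheme determines\\ a hyperbolic curve over $\overline{\F}_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Otabe showed that the tame fundamental group scheme of a hyperbolic curve over $\overline{\F}_p$ changes under every non-constant deformation. We prove that it determines the curve up to Frobenius twist, among all curves over all algebraically closed fields of characteristic $p$. An injective homomorphism which is bijective on points already suffices, and the resulting isomorphism of \'etale parts comes from a unique isomorphism of schemes. As an application, we prove the weak Hom-version conjecture for tame fundamental groups in every genus, when the source is a closed point of the moduli space.
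\end{abstract}

\maketitle

\section{Introduction}

Let $U$ be a smooth connected curve of type $(g,n)$ over an algebraically closed field $k$ of characteristic $p>0$. Its \textit{tame fundamental group scheme} $\pi^{\tame}(U)$ (cf.\ \cite[\S10]{BV15}) classifies the torsors over $U$ under finite linearly reductive group schemes. Its group of $k$-points is the prime-to-$p$ \'etale fundamental group, which we denote by $\Pi(U)$ and which depends only on $(g,n)$. Its identity component records the $\mu_{p^r}$-torsors over the prime-to-$p$ coverings of $U$. Keeping only the $\mu_p$-torsors gives a quotient $\pi^{\tame}(U)^{\scrD}$ (cf.\ \S\ref{sec:tame}).

Put $k_0\Def\overline{\F}_p$. Otabe \cite[Theorem 1.1]{Ot} proved that, for a hyperbolic curve over $k_0[[t]]$ whose geometric generic fiber is not defined over $k_0$, the two geometric fibers have non-isomorphic tame fundamental group schemes. He asked whether only finitely many hyperbolic curves over $k_0$ can share this group scheme, and observed that this holds for proper curves \cite[Remark 5.17]{Ot}. Our main result says that the group scheme determines the curve.

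\begin{thm}(cf.\ \S\ref{sec:proofs})\label{thm:main}
Let $U_1$ be a hyperbolic curve over $k_0$, and $U_2$ a smooth connected curve over an algebraically closed field $k\supset k_0$. The following are equivalent.
\begin{enumerate}
\item[(a)] $U_2$ is $k$-isomorphic to the base change of $U_1$ along some embedding $k_0\hookrightarrow k$.
\item[(b)] The $k$-group schemes $\pi^{\tame}(U_2)$ and $\pi^{\tame}(U_1)\times_{k_0}k$ are isomorphic.
\item[(c)] There is an injective homomorphism $\pi^{\tame}(U_2)^{\scrD}\to\pi^{\tame}(U_1)^{\scrD}\times_{k_0}k$ which is bijective on $k$-points.
\item[(d)] There is an isomorphism $\Pi(U_1)\simeq\Pi(U_2)$ such that $\dim H^1_{\fppf}(V_1,\mu_p)=\dim H^1_{\fppf}(V_2,\mu_p)$ for all corresponding coverings $V_i\to U_i$.
\end{enumerate}
If $k=k_0$, then every isomorphism $\Pi(U_1)\simeq\Pi(U_2)$ arising in (b), (c) or (d) is induced, up to conjugation, by a unique isomorphism of schemes $U_1\simeq U_2$.
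\end{thm}

The two curves need not lie in a common family. The theorem contains Otabe's theorem and answers his question. Condition (c) lists the properties of his cospecialization map \cite[Theorem 1.3]{Ot}. Since this condition is one-sided, the method also applies to homomorphisms between Grothendieck's tame fundamental groups.

\begin{thm}(cf.\ \S\ref{sec:proofs})\label{thm:hom}
Let $U_1/k_0$ and $U_2/k$ be hyperbolic curves of the same type, and $\psi\colon\pi_1^{\rmt}(U_1)\to\pi_1^{\rmt}(U_2)$ an open continuous homomorphism. Then condition (a) above holds and $\psi$ is an isomorphism. If $k=k_0$, then $\psi$ is induced, up to conjugation, by a unique isomorphism of schemes.
\end{thm}

Both theorems follow from one statement about multiplicities. For a finite continuous $\F_p[\Pi(U)]$-module $W$, we set
\[
m_U(W)\Def\dim_{\F_p}\Hom_{\Pi(U)}\bigl(W,\varinjlim_V H^1_{\fppf}(V,\mu_p)\bigr),
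\]
where $V$ runs over the coverings given by the open subgroups of $\Pi(U)$. We call $W$ \textit{rational} if its Brauer character has values in $\Q$. We call an isomorphism $\Pi(U_1)\to\Pi(U_2)$ \textit{monotone} if, after identifying the two groups through it, $m_{U_1}(W)\ge m_{U_2}(W)$ for all rational $W$.

\begin{thm}(cf.\ \S\ref{sec:monotone})\label{thm:key}
Let $U_1,U_2$ be hyperbolic curves over $k_0$. Every monotone isomorphism $\Pi(U_1)\to\Pi(U_2)$ is induced, up to conjugation, by a unique isomorphism of schemes $U_1\to U_2$.
\end{thm}

Let us describe the proof. After a reduction to proper curves, we show that a monotone isomorphism respects the action of a power of Frobenius, and then apply the prime-to-$p$ Grothendieck conjecture over finite fields, proved by Sa\"idi and Tamagawa \cite{ST09}. Monotonicity says that torsion points on certain theta divisors of the first curve have multiples on the corresponding theta divisors of the second. We show that, after a twist by a suitable representation of an $\ell$-group, these divisors are irreducible and in general position. Counting their rational points first bounds the fields of definition of many torsion points on the second Jacobian. These points then bound the fields of definition of all coverings, and this recovers the Galois action.

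\begin{rem}
\begin{enumerate}
\item For the full tame fundamental group, reconstruction of the curve is a conjecture of Tamagawa, who proved it over $k_0$ in genus $0$ \cite{Ta03}. Sarashina \cite{Sa20} treated the \'etale fundamental group in type $(1,1)$ for odd $p$. Finiteness theorems are due to Raynaud \cite{Ra02}, Pop--Sa\"idi \cite{PS03} and Tamagawa \cite{Ta04}. The first assertion of Theorem \ref{thm:hom} is the weak Hom-version conjecture of Hu--Yang--Zong for a closed source point, which they proved in genus $0$ \cite{HYZ}.

\item The use of torsion points on Raynaud's theta divisor comes from \cite{Ra82,Ra02,PS03,Ta04}. Controlling fields of definition by climbing a tower of finite fields is an idea of Bogomolov--Korotiaev--Tschinkel \cite{BKT10}. In \S\ref{sec:theta} we deform cohomology groups in the manner of Green--Lazarsfeld \cite{GL91}. The results there are analogous to those of Helton--Klep--Vol\v{c}i\v{c} \cite{HKV18} on linear matrix pencils, and the auxiliary Lemma \ref{lem:exist} is a variant of Faltings' criterion for semistability \cite{Fa93}. Lemma \ref{lem:normal} is modeled on Jarden's theorem on normal automorphisms \cite{Ja80}.

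\item For (c)$\Rightarrow$(a), the hypothesis that $U_1$ be defined over $k_0$ is necessary: any other curve satisfies (c) with $U_2$ one of its specializations to $k_0$ (cf.\ \S\ref{sec:proofs}). We do not settle whether an \textit{isomorphism} of tame fundamental group schemes determines the point of the moduli space when neither curve is defined over $k_0$.
\end{enumerate}
\end{rem}

The paper is arranged as follows. In \S\ref{sec:pre}, we collect the known results that we need. In \S\ref{sec:theta}, we study theta divisors of vector bundles on coverings of $\ell$-power degree. In \S\ref{sec:galois}, we recover the Galois action. The three theorems above are proved in \S\ref{sec:main}.

\section{Preliminaries}\label{sec:pre}

All curves are smooth and connected. For a curve $U$ over an algebraically closed field $k\supset k_0$ and an open subgroup $H\subset\Pi(U)$, we denote by $U_H$ the corresponding covering, by $X_H$ its compactification, by $S_H$ its set of cusps and by $J_H$ the Jacobian of $X_H$.

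\subsection{The tame fundamental group scheme}\label{sec:tame}

By \cite[\S4.1 and Corollary 4.16]{Ot}, we have
\begin{equation}\label{eq:structure}
\pi^{\tame}(U)=\Delta(M)\rtimes\Pi(U),\qquad \pi^{\tame}(U)^{\scrD}=\Delta(M[p])\rtimes\Pi(U),
\end{equation}
where $M=\varinjlim_{H,r}H^1_{\fppf}(U_H,\mu_{p^r})$ and $\Delta(M)$ is the diagonalizable group scheme with character group $M$. The pair $(\Pi(U),M)$ depends only on the scheme $U$, and is unchanged under extension of $k$ \cite[Proposition 4.17]{Ot}. The module $M[p]$ is semisimple, and $M[p]^H=H^1_{\fppf}(U_H,\mu_p)$. Kummer theory gives an exact sequence
\begin{equation}\label{eq:kummer}
0\to J_H[p](k)\to H^1_{\fppf}(U_H,\mu_p)\to\F_p[S_H]^{\deg=0}\to0 .
\end{equation}
Since $m_{U_H}(W)=m_U(\Ind W)$, monotonicity passes to open subgroups.

Suppose that $g,n\ge1$, and let $U(N)$ be the covering with group $\Pi(U)^{\ab}/N$. We will use the following form of Tamagawa's limit formula (cf.\ \cite[Corollary 4.11]{Ta03}, \cite[proof of Theorem 5.16]{Ot}):
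\begin{equation}\label{eq:limit}
\lim_{N=p^f-1,\ f\to\infty}\frac{\dim H^1_{\fppf}(U(N),\mu_p)}{N^{2g+n-1}}=g .
\end{equation}

\subsection{Theta divisors}

Let $X$ be a proper curve of genus $g\ge2$, with Jacobian $J$ and principal polarization $\theta$. For a vector bundle $F$ with $\chi(F)=0$, let
\[
\Theta_F\Def\{a\in J\mid H^0(F\otimes a)\ne0\},
\]
with the scheme structure given by the determinant of cohomology. We say that $F$ \textit{has a theta divisor} if $\Theta_F\neq J$. Then $\Theta_F$ is a divisor of class $(\rk F)\theta$. For an \'etale covering $\pi$ and a line bundle $L$ of degree $0$ on it, $\Theta_{F\otimes\pi_*L}$ is the pullback of $\Theta_{\pi^*F}$ under $a\mapsto L+\pi^*a$.

Let $B$ be the cokernel of $\scrO_X\to\mathrm{Fr}_*\scrO_X$, where $\mathrm{Fr}$ is the absolute Frobenius. This bundle commutes with \'etale pullback, satisfies $\chi(B)=0$, has a theta divisor \cite[Th\'eor\`eme 4.1.1]{Ra82}, and is stable \cite{Jo04}.

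A \textit{representation} will mean a continuous finite dimensional representation over $k_0$. A representation $\rho$ of $\Pi(X)$ defines a vector bundle $E(\rho)$. Induction corresponds to direct image, and the characters are identified with the prime-to-$p$ torsion points of $J$. We set $B(\rho)\Def B\otimes E(\rho)$ and $\Theta(\rho)\Def\Theta_{B(\rho)}$, and call $\rho$ \textit{ordinary} if $H^0(B(\rho))=0$. For $u\in\widehat{\Z}^{\times}$, the \textit{cyclotomic twist} $\rho^u$ is the representation whose Brauer character at $h$ is that of $\rho$ at $h^u$. A representation has finitely many cyclotomic twists. They commute with tensor products and induction.

\begin{lem}\label{lem:B}
(1) If $\rho$ is irreducible, then $B(\rho)$ is stable. If $B(\rho)\simeq B(\rho')$, then $\rho\simeq\rho'$.

(2) We have $m_X(W)\le(g-1)\dim W+\dim W^{\Pi(X)}$, with equality if and only if $W\otimes k_0$ is ordinary.
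\end{lem}

\begin{proof}
(1) On a Galois covering trivializing $\rho$ and $\rho'$, the bundle $B(\rho)$ becomes the equivariant bundle $B\otimes\rho$. As $B$ is stable, the subbundles of the same slope are given by subspaces of $\rho$, and the homomorphisms to $B\otimes\rho'$ by linear maps. Both assertions follow by descent.

(2) The module $J_H[p](k)$ is dual to $H^1(X_H,\F_p)$, so $m_X(W)=\dim H^1(X,W)$. By Artin--Schreier theory, this is the stable rank of Frobenius on $H^1(E(W))$. This space has the stated dimension, and the kernel of Frobenius on it is $H^0(B\otimes E(W))$.
\end{proof}

\subsection{Results over finite fields}

\begin{lem}(cf.\ \cite[\S4.3]{Ra82})\label{lem:avoid}
Let $Z$ be a proper closed subset of an abelian variety $A$. For every sufficiently large $N$ prime to $p$, there is $a\in A[N]$ such that $ua\notin Z$ for all $u\in\widehat{\Z}^{\times}$.
\end{lem}

\begin{proof}
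If $d=\dim A$, then $Z\cap A[N]$ has $O(N^{2d-2})$ points. These have $O(N^{2d-1})$ multiples.
\end{proof}

\begin{thm}(cf.\ \cite{Bo95})\label{thm:Boxall}
Let $Z$ be a closed subset of an abelian variety over $k_0$, and $\ell\neq p$ a prime. The $\ell$-power torsion points of $Z$ lie in finitely many translates of abelian subvarieties contained in $Z$.
\end{thm}

\begin{thm}(cf.\ \cite[Theorem 1]{ST09})\label{thm:ST}
Every isomorphism between the geometrically pro-prime-to-$p$ fundamental groups of two hyperbolic curves over finite fields of characteristic $p$ arises from a unique isomorphism between the corresponding profinite \'etale coverings, lying over an isomorphism of the curves as schemes.
\end{thm}

\section{Theta divisors on coverings of $\ell$-power degree}\label{sec:theta}

In this section, $Y$ is a proper curve of genus $g\ge2$ over $k_0$ with Jacobian $J$, and $\ell\ne p$ is a prime. An \textit{$\ell$-covering} is a connected \'etale covering whose Galois closure has $\ell$-power degree. It is a tower of cyclic coverings.

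\subsection{Existence}

\begin{lem}\label{lem:exist}
Let $F$ be a semistable bundle on $Y$ with $\chi(F)=0$. Its pullback to every sufficiently large $\ell$-covering has a theta divisor.
\end{lem}

\begin{proof}
For an $\ell$-covering $Y'$, let $h(Y')$ be the minimum of $h^0(Y',F\otimes L)$ for $L\in\Pic^0(Y')$. Pulling back a general line bundle shows that $h(Y')/[Y':Y]$ does not increase in a cyclic step, hence in any $\ell$-covering.

We claim that this ratio is an integer when $Y'/Y$ is Galois, say with group $G$. On the Picard stack of $Y'$ in degree $0$, the spaces $H^1(F\otimes L)$ are the fibers of a $G$-equivariant coherent sheaf $\mathcal{R}$ of rank $h(Y')$, on which scalars act with weight one. Let $C\subset G$ be cyclic. The derived pullback of $\mathcal{R}$ to $\Pic^0(Y'/C)$ is a perfect complex with an action of $C$. The class of its fiber in the representation ring of $C$ is therefore constant. A character $\beta$ of $C$ gives a point of $\Pic^0(Y'/C)$ whose pullback is $\scrO_{Y'}$, with the linearization multiplied by $\beta$. Comparing the fibers at $0$ and $\beta$, we see that the class is invariant under multiplication by every $\beta$. Thus the derived fiber of $\mathcal{R}$ at $\scrO_{Y'}$ is a virtual representation of $G$ whose Brauer character vanishes outside the identity. So $\#G$ divides its dimension $h(Y')$.

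Hence the ratio attains its minimum, and after replacing $Y$ we may assume that it is constant. Suppose that $h\Def h(Y)>0$. Let $O\subset J$ be the open set where $h^0(F\otimes a)=h$. Let $F'\subset F$ be the smallest subbundle with $H^0(F'\otimes a)=H^0(F\otimes a)$ for all $a\in O$, or equivalently for all $a$ in a dense subset of $O$. The corresponding subbundle on an $\ell$-covering contains the pullback of $F'$. After replacing $Y$ so as to maximize the rank, we may assume that it always equals this pullback.

Let $\eta\in J$ have $\ell$-power order, let $\pi$ be the cyclic covering it defines, and suppose that $a+\langle\eta\rangle\subset O$. The function $L\mapsto h^0(\pi^*F'\otimes L)$ is constant near $\pi^*a$, so all sections extend to first order deformations of $\pi^*a$. In particular, the cup product
\[
H^1(\eta)\otimes H^0(F'\otimes a)\to H^1(F'\otimes a\otimes\eta)
\]
is zero. By Serre duality, the pairing between $H^0(F'\otimes a)$ and $H^0(\Omega^1_Y\otimes (F'\otimes a')^{\vee})$ vanishes for $a'=a+\eta$. Such pairs $(a,a')$ are dense, so the pairing vanishes on all of $O\times O$. Since the sections of the $F'\otimes a$ generically generate $F'$, we get $H^1(F'\otimes a')=0$. Thus $\chi(F')=h>0$, which contradicts semistability.
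\end{proof}

\subsection{General cyclic towers}

\begin{definition}
A subgroup $\Lambda\simeq\Q_\ell/\Z_\ell$ of $J(k_0)$ is \textit{general} if a generator $v\in T_\ell J$ of its Tate module is not an eigenvector of any element of $\End(J)\setminus\Z$. For a power $N$ of $\ell$, we denote by $\pi\colon Y_N\to Y$ the cyclic covering with $\ker\pi^*=\Lambda[N]$, and by $J_N$ its Jacobian.
\end{definition}

The condition excludes only countably many proper subspaces for $v$. A general $\Lambda$ meets every proper algebraic subgroup of $J$ in a finite set. In particular, it is Zariski dense. We fix such a $\Lambda$ for the rest of this section.

\begin{lem}\label{lem:bounded}
For a proper closed subset $Z\subset J$, the number $\#((a+\Lambda)\cap Z)$ is bounded independently of $a\in J(k_0)$.
\end{lem}

\begin{proof}
The image $R$ of $J\times Z^{g+1}\to J^{g+1}$, $(a,(z_i))\mapsto(z_i-a)$, has dimension less than $g(g+1)$. By Theorem \ref{thm:Boxall}, $R\cap\Lambda^{g+1}$ lies in finitely many translates of proper abelian subvarieties. Each of these subvarieties meets some coordinate axis of $\Lambda^{g+1}$ in a finite set. So there is a constant $c$ with $\#(R\cap T^{g+1})\le c(\#T)^g$ for every finite $T\subset\Lambda$. If $a+T\subset Z$, then $T^{g+1}\subset R$, whence $\#T\le c$.
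\end{proof}

\begin{lem}\label{lem:ample}
Suppose that $F$ has a theta divisor. For $N$ sufficiently large and $L$ in a dense open subset of $J_N$, the bundle $F\otimes\pi_*L$ has a theta divisor all of whose irreducible components are ample.
\end{lem}

\begin{proof}
The bundle $\pi^*F$ has a theta divisor. Let $Z$ be one of its components. For the geometric generic point $L$ of $J_N$, the components of $\{a\mid L+\pi^*a\in Z\}$ are Galois conjugate, hence numerically equivalent. It is therefore enough to show that the class of $Z$ pulls back to a multiple of $\theta$ on $J$. We may replace $Z$ by the sum of its distinct conjugates under $G=\Gal(Y_N/Y)$. Let $\mathcal{E}$ be the resulting $G$-invariant alternating form on $T_\ell J_N$, and $\varepsilon$ its pullback to $T_\ell J$.

Write $\langle\ ,\ \rangle$ for the form of $\theta$. We have $\pi^*v\in NT_\ell J_N$, and dually
\[
T'\Def\Nm(T_\ell J_N)=\{x\in T_\ell J\mid\langle x,v\rangle\equiv0\bmod N\}.
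\]
For $x=\Nm x'$, invariance gives $\varepsilon(x,y)=N\mathcal{E}(x',\pi^*y)$. Since $T_\ell J/T'$ is cyclic and $\varepsilon$ is alternating, $N$ divides $\varepsilon$. So $\varepsilon=N\langle\ ,e\ \rangle$ for a symmetric $e\in\End(J)$. The same formula with $y=v$ shows that
\begin{equation}\label{eq:eigen}
\langle x,ev\rangle\equiv0\bmod N\quad\text{whenever }\langle x,v\rangle=0.
\end{equation}
Both $Z$ and $\Theta_{\pi^*F}-Z$ are effective, hence nef, so $0\le e\le\rk F$. This leaves finitely many possibilities for $e$, independently of $N$. As $\Lambda$ is general, any of them which is not in $\Z$ violates \eqref{eq:eigen} for large $N$.
\end{proof}

\subsection{The local structure}

Let $F_1,\dots,F_m$ be stable bundles on $Y$ having theta divisors all of whose components are ample. Let $\Sigma\subset J$ be the set of points $e$ such that $e-Z=Z'$ for some components $Z,Z'$ of $\bigcup_i\Theta_{F_i}$. By ampleness, $\Sigma$ is finite.

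\begin{prop}\label{prop:local}
For all sufficiently large $N$, the following holds. Let $a_1,\dots,a_m\in J(k_0)$ be such that
\begin{enumerate}
\item[(i)] $a_i+a_j\notin\Sigma+\Lambda[N]$ for all $i,j$;
\item[(ii)] the $mN$ bundles $F_i\otimes(a_i+\beta)$, $\beta\in\Lambda[N]$, are pairwise non-isomorphic.
\end{enumerate}
Then each divisor $D_i\Def\Theta_{\pi^*F_i}-\pi^*a_i$ of $J_N$ is normal near $0$, and every component of $\bigcap_iD_i$ through $0$ has codimension $m$.
\end{prop}

\begin{proof}
We will construct a deformation of $\scrO_{Y_N}$ along which the equations of the $D_i$ begin with determinants of independent generic matrices.

Let $T$ be the set of pairs $t=(i,b)$ with $b\in(a_i+\Lambda[N])\cap\Theta_{F_i}$. Its cardinality is bounded by Lemma \ref{lem:bounded}. Put $\calG_t=F_i\otimes b$, $\calG=\bigoplus_t\calG_t$ and $O=J\setminus\Theta_{\calG}$. Let $\delta$ run over the differences $b'-b$ with $(i,b),(i,b')\in T$. The hypotheses imply:
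\begin{itemize}
\item[$(*)$] the $\calG_t$ are pairwise non-isomorphic, and $\delta-Z\not\subset\Theta_{\calG}$ for every $\delta$ and every component $Z$ of $\Theta_{\calG}$.
\end{itemize}
Set $\calV_\delta\Def\bigoplus_t\Hom(H^0(\calG_t),H^1(\calG_t\otimes\delta))$. Since $\pi_*\scrO_{Y_N}=\bigoplus_{\beta\in\Lambda[N]}\beta$, we have
\begin{equation}\label{eq:V}
\calV\Def\bigoplus_\delta\calV_\delta=\bigoplus_{i=1}^m\Hom\bigl(H^0(\pi^*(F_i\otimes a_i)),H^1(\pi^*(F_i\otimes a_i))\bigr).
\end{equation}

A \textit{chain} $c$ of degree $\delta$ and length $r\ge2$ consists of distinct points $x_1,\dots,x_r\in Y$ and elements $\beta_1,\dots,\beta_{r-1}\in J$. We put $\beta_0=0$, $\beta_r=\delta$ and $\eta_j=\beta_j-\beta_{j-1}$. We require that $\eta_S\Def\sum_{j\in S}\eta_j$ lie in $O$ for every non-empty proper subset $S\subset\{1,\dots,r\}$. Choose a local parameter $z_j$ and a local generator $e_j$ of $\eta_j$ at $x_j$.

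Starting from $s_0\in H^0(\calG)$, let $s_j$ for $0<j<r$ be the unique section of $\calG\otimes\beta_j$ which is regular outside $x_j$ and has the same polar part at $x_j$ as $s_{j-1}e_j/z_j$. The polar part of $s_{r-1}e_r/z_r$ at $x_r$ defines a class in $H^1(\calG\otimes\delta)$. This construction gives an element $w_c\in\calV_\delta$. Taking the triples $(x_j,\eta_j,e_j/z_j)$ in the order given by a permutation $\tau$, we obtain $w_{c,\tau}\in\calV_\delta$ in the same way. We set $\overline{w}_c\Def\sum_\tau w_{c,\tau}$. Other choices of $e_j,z_j$ multiply all these elements by a common scalar.

\smallskip
\textit{Step 1: the $w_c$ span $\calV_\delta$.}
For $\beta\in O$ and $x\neq y$, let $K_\beta(y,x)\colon\calG|_x\to\calG|_y$ send a simple polar part at $x$ to the value at $y$ of the corresponding section of $\calG\otimes\beta(x)$. This map is defined up to a scalar. It is invertible if $H^0(\calG\otimes\beta(x-y))=0$, which holds on a neighborhood of the diagonal. Let $\calA(y,x)$ be the span of all composites of such maps leading from $x$ to $y$, including the identity if $x=y$.

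Let $W\subset\calG|_x$ be a submodule for the algebra $\calA(x,x)$, and fix $\beta\in O$. The sections of $\calG\otimes\beta(x)$ with polar part in $W$ determine a subbundle $\calG'\subset\calG$ with $\calG'|_x=W$. For general $y$, the map $K_\beta(x,y)$ injects $\calA(y,x)W$ into $W$, so
\[
\calG'|_y=K_\beta(y,x)W=\calA(y,x)W .
\]
Hence a section of $\calG\otimes\beta(y)$ with polar part in $\calG'|_y$ is a section of $\calG'\otimes\beta(y)$. It follows that $h^0(\calG'\otimes\beta(y_1+\dots+y_n))\ge n\rk\calG'$ for all $n$ and general $y_i$. Thus $\chi(\calG')\ge0$, and by stability and $(*)$, $\calG'$ is the sum of some of the $\calG_t$.

So the modules $\calG_t|_x$ are simple and pairwise non-isomorphic. By the density theorem, $\calA(x,x)=\prod_t\End(\calG_t|_x)$, and hence $\calA(y,x)=\bigoplus_t\Hom(\calG_t|_x,\calG_t|_y)$ for general $y$. Evaluations at general points span $H^0(\calG_t)^{\vee}$, and simple polar parts at general points span $H^1(\calG_t\otimes\delta)$. Finally, restricting to chains is a dense open condition on the $x_j$ and $\beta_j$, and does not change the span.

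\smallskip
\textit{Step 2: the $\overline{w}_c$ span $\calV_\delta$.}
Let $f$ be a linear form vanishing on all $\overline{w}_c$. Fix $x_1,\dots,x_r$ and let $(\beta_j)$ vary in $J^{r-1}$. Let $\mathcal{P}$ be a Poincar\'e bundle, and put $\mathcal{L}_j=\mathcal{P}_{x_{j+1}}\otimes\mathcal{P}_{x_j}^{-1}$. Each $f(w_{c,\tau})$ is a rational section of $\boxtimes_j\mathcal{L}_j$, regular wherever the proper partial sums of the $\eta_j$ in the order $\tau$ lie in $O$. In particular, $f(w_c)\in\bigotimes_jH^0(O,\mathcal{L}_j)$. By Step 1, it suffices to prove that $f(w_c)=0$.

Suppose not. The bundle $\mathcal{L}_j$ is non-trivial and algebraically equivalent to zero, so $H^0(J,\mathcal{L}_j)=0$. A section over $O$ is thus determined by its polar parts along the components of $\Theta_{\calG}$. Hence there are components $Z_1,\dots,Z_{r-1}$, with local rings $R_j$ and uniformizers $t_j$, such that $f(w_c)$ has non-zero image in $\bigotimes_j(R_j[1/t_j]/R_j)$. This module is a union of successive extensions of the integral domain $\bigotimes_j R_j/t_j$. So it injects into its localization
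\begin{equation}\label{eq:polar}
R[1/t_1\cdots t_{r-1}]\Big/\sum_jR[1/t_1\cdots\widehat{t_j}\cdots t_{r-1}],
\end{equation}
where $R$ is the local ring of $J^{r-1}$ at the generic point $\xi$ of $\prod_jZ_j$.

If $S$ is not an initial segment $\{1,\dots,j\}$, then $\eta_S(\xi)\in O$. Indeed, if $S=\{j+1,\dots,r\}$, then $\eta_S=\delta-\beta_j$ and we use $(*)$. Otherwise $\eta_S$ involves at least two of the $\beta_j$, with coefficients $\pm1$. It then maps $\prod_jZ_j$ onto $J$, because any two ample divisors meet. Now a permutation $\tau\ne\mathrm{id}$ misses some initial segment $\{1,\dots,j\}$. So $f(w_{c,\tau})$ lies in the $j$-th term of the denominator of \eqref{eq:polar}. Therefore $f(w_c)=-\sum_{\tau\neq\mathrm{id}}f(w_{c,\tau})$ has image zero, a contradiction.

\smallskip
\textit{Step 3: the choice of $N$.}
A \textit{system} consists of two finite lists of chains of degree $b'-b$ for each pair $(i,b),(i,b')\in T$, where all the points of $Y$ that occur are distinct. For such a point $x$, write $\eta_x,e_x,z_x$ for the attached data and $r_x$ for the length of its chain. We introduce a variable $\epsilon_x$ of weight $1/r_x$. Thus $\epsilon^c\Def\prod_{x\in c}\epsilon_x$ has weight one. We call the system \textit{good} if
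\begin{itemize}
\item the $\overline{w}_c$ in each list span the corresponding $\calV_\delta$;
\item $\sum n_x\eta_x\in O$ for every monomial $\prod\epsilon_x^{n_x}\ne1$ of weight at most one, other than the $\epsilon^c$.
\end{itemize}
For such a monomial, $n_x$ is non-constant on some chain, so $\sum n_x\eta_x$ is a surjective function of the parameters $\beta_j$. By Step 2 and the density of $\Lambda$, there is a good system with all $x_j\in Y(k_0)$ and all $\beta_1,\dots,\beta_{r-1}\in\Lambda$.

So far we have used only $(*)$, and the argument remains valid when the points $b$ have coordinates in any algebraically closed extension of $k_0$. Since $\#T$ is bounded, the tuples of points $b$ satisfying $(*)$ range over finitely many constructible subsets of powers of $J$. For fixed $x_j$ and $\beta_1,\dots,\beta_{r-1}$, goodness is a constructible condition on the tuple, since it is open on each stratum where the cohomology groups have constant dimension. By compactness of the constructible topology, finitely many choices suffice for all tuples. We take $N$ so large that it kills the finitely many elements of $\Lambda$ chosen. This bound is independent of the $a_i$. Since $\delta\in\Lambda[N]$, we now have a good system with all $\eta_x\in\Lambda[N]$.

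\smallskip
\textit{Step 4: the deformation.}
Regard $e_x$ as an invertible function near $\pi^{-1}(x)$. The divisors of the functions $1+\epsilon_xe_x/z_x$, taken near $\pi^{-1}(x)$, define a morphism $\gamma$ to $(J_N,0)$ from an \'etale neighborhood of the origin in the affine space with coordinates $\epsilon_x$.

Let $C^0$ be the space of sections of $\pi^*(F_i\otimes a_i)$ outside the fibers $\pi^{-1}(x)$, let $C^1$ be the space of polar parts along these fibers, and let $d\colon C^0\to C^1$ be the natural map. Over every Artinian quotient of $k_0[[\epsilon]]$, the cohomology of the deformed bundle is computed by $d+d'$, where $d'(s)$ has component at $x$ equal to the polar part of $\epsilon_xe_xs/z_x$. Choose splittings of the complex which respect the grading by $\Lambda[N]$, and let $h\colon C^1\to C^0$ be the resulting partial inverse of $d$. Eliminating the invertible part of $d$, we find that $\gamma^{-1}D_i$ is defined by the determinant of
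\[
\Phi_i=\mathrm{pr}\circ d'\circ\sum_{n\ge0}(-hd')^n\colon H^0[[\epsilon]]\to H^1[[\epsilon]].
\]
The coefficient of $\prod\epsilon_x^{n_x}$ maps $H^0(\calG_t)$ to $H^1(\calG_t\otimes\sum n_x\eta_x)$. By goodness, only the monomials $\epsilon^c$ occur in weight at most one. The coefficient of $\epsilon^c$ is a sum over the orderings of $c$, and equals $\pm\overline{w}_c$. Thus
\[
(\Phi_i)_i=\Psi+(\text{terms of weight}>1),\qquad\Psi=(\Psi_i)_i\Def\sum_c\pm\epsilon^c\,\overline{w}_c .
\]

The morphism $\Psi$ to $\calV$ is flat, since it is a product of monomial maps in disjoint variables followed by a linear surjection. It is smooth unless both a first list and a second list contain a chain with two vanishing coordinates. So it is smooth outside a subset of codimension $4$. Recall that a generic determinant is singular only in codimension $4$ in the space of matrices. By \eqref{eq:V}, the singular locus of $\det\Psi_i=0$ has codimension at least $4$ in the affine space, and the common zeros of the $\det\Psi_i$ have codimension at least $m$.

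Since $\det\Psi_i$ is the initial form of $\det\Phi_i$, the same bounds hold for the $\det\Phi_i$ at the origin. The inverse image of the singular locus of $D_i$ is contained in that of $\gamma^{-1}D_i$, and inverse images under morphisms of smooth varieties do not increase local codimension. So the same bounds hold for the $D_i$ at $0$. Normality follows from Serre's criterion.
\end{proof}

\subsection{General translates}

\begin{cor}\label{cor:general}
Let $F_1,\dots,F_m$ be as above, and suppose that the $F_i\otimes\beta$, for $1\le i\le m$ and $\beta\in\Lambda$, are pairwise non-isomorphic. Let $\iota\colon A\to J$ be a homomorphism of abelian varieties with finite kernel, where $\dim A\ge3$. For $N$ sufficiently large and $L$ in a dense open subset of $J_N$, the closed sets $Z_i\Def\iota^{-1}\Theta_{F_i\otimes\pi_*L}$ have the following properties.
\begin{enumerate}
\item Each $Z_i$ is an irreducible ample divisor.
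\item If $m>\dim A$, then $\bigcap_iZ_i$ is finite.
\item There is an integer $n_0$ such that no $Z_i$ contains a sum $S+S'$ with $\#S=\#S'=n_0$.
\end{enumerate}
\end{cor}

\begin{proof}
By constructibility, it suffices to treat the geometric generic point $L$. Put $A'=\pi^*\iota A$.

(1) By Proposition \ref{prop:local}, the non-normal locus of $\Theta_{\pi^*F_i}$ meets $A'$ in a finite set. So it meets the generic fiber of $J_N\to J_N/A'$ in a finite set. The generic fiber of $\Theta_{\pi^*F_i}\to J_N/A'$ is a hypersurface of dimension at least $2$, and is therefore normal. Extension of the base field and pullback by an isogeny preserve the property of being geometrically unibranch. So $Z_i$ is unibranch. It is also an ample divisor, hence connected, and thus it is irreducible.

(2) Apply the proposition with $a_1=\dots=a_m\in\iota A$. The components of $\bigcap_i\Theta_{\pi^*F_i}$ of codimension less than $m$ meet $A'$, hence a general translate of $A'$, in a finite set. The other components miss a general translate.

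(3) Otherwise, by compactness, some $Z_i$ contains the sum of two infinite sets over an algebraically closed field $\Omega\supset k_0(J_N)$. Taking closures, we get curves $C,C'\subset A_\Omega$ with $C+C'\subset Z_i$. Choose a $k_0$-valued place of $\Omega$ over $k_0$ which specializes $L$ to $0$. The reductions of $C(\Omega)$ and $C'(\Omega)$ are infinite, since a curve meets every ample divisor defined over $k_0$.

Put $n=2\dim A+1$. We can successively choose $y_1,\dots,y_n\in C$ and $y_1',\dots,y_n'\in C'$ so that the reductions of the $n^2$ points $\iota(y_j+y'_{j'})$ satisfy (i) and (ii) for $n^2$ copies of $F_i$. Indeed, each choice has to avoid only finitely many reductions, since $F_i\otimes a\simeq F_i$ implies $a\in J[\rk F_i]$. Consider the closed subset of $J_N\times A^{2n}$ defined by the conditions $L+\pi^*\iota(y_j+y'_{j'})\in\Theta_{\pi^*F_i}$. It has a component which dominates $J_N$ and contains the reduction of our point. Its fiber over $A^{2n}$ at this reduction has codimension at most $2n\dim A<n^2$ in $J_N$. This contradicts the proposition.
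\end{proof}

\section{Reconstruction of the Galois action}\label{sec:galois}

Let $X_1,X_2$ be proper curves of genus $g$ over $k_0$ with Jacobians $J_1,J_2$. We fix an isomorphism $\Pi(X_1)\simeq\Pi(X_2)$ and denote both groups by $\Pi$. This identifies the prime-to-$p$ torsion points of $J_1$ and $J_2$. We write $\Theta_i(\rho)\subset J_i$ for the set $\Theta(\rho)$ formed on $X_i$.

\begin{thm}\label{thm:galois}
Assume the following.
\begin{enumerate}
\item[(A)] Every representation of $\Pi$ which is not ordinary on $X_1$ has a cyclotomic twist which is not ordinary on $X_2$.
\item[(B)] There is a homomorphism $\iota\colon A=A_0^{15}\to J_1$ with finite kernel, where $A_0$ is a non-zero abelian variety.
\end{enumerate}
Then, for models of $X_1$ and $X_2$ over a sufficiently large finite field, the two outer Galois actions on $\Pi$ coincide.
\end{thm}

The proof occupies this section. Fix $\ell\in\{2,3,5\}\setminus\{p\}$. Choose a finite field $\F_q$ over which the curves, their base points, $A_0$, $\iota$ and all points of $J_i[\ell]$ are defined. We may assume that no quotient of a Frobenius eigenvalue of $J_2$ by one of $J_1$ is a root of unity other than $1$. Let $K$ be the $\Z_\ell$-extension of $\F_q$, and put
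\[
\Gamma\Def\Gal(k_0/K)=\prod_{\lambda\ne\ell}\Z_\lambda .
\]
For an abelian variety over $K$ and a prime $\nu\neq\ell$, the group of $K$-rational $\nu$-power torsion points is finite. After multiplying $\iota$ by a power of $p$, we may therefore assume that $P\Def\iota A(K)$ consists of characters of $\Pi$. By (A), for every representation $\tau$ of $\Pi$,
\begin{equation}\label{eq:transfer}
a\in P\cap\Theta_1(\tau)\ \Longrightarrow\ ua\in\Theta_2(\tau^u)\text{ for some }u\in\widehat{\Z}^{\times}.
\end{equation}

For $\sigma\in\Gal(k_0/\F_q)$, let $\sigma_i$ be the automorphism of $\Pi$ given by $X_i$. For a representation $\rho$, put $\sigma_i\rho\Def\sigma\circ\rho\circ\sigma_i^{-1}$. This corresponds to conjugating $E(\rho)$ on $X_i$, so $\Theta_i(\sigma_i\rho)=\sigma\Theta_i(\rho)$. Let $\Xi$ be the kernel of the maximal pro-$\ell$ quotient of $\Pi$. The group $\Gamma$ has order prime to $\ell$ and acts trivially on $\Pi^{\ab}/\ell$. Hence both of its actions on $\Pi/\Xi$ are trivial. It also fixes the $\ell$-power roots of unity. So both actions fix every character of $\ell$-power order of every open subgroup containing $\Xi$.

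\subsection{Twisting by representations of $\ell$-groups}

\begin{prop}\label{prop:twist}
Let $H\supset\Xi$ be an open subgroup of $\Pi$, and $\rho_1,\dots,\rho_m$ representations of $H$ whose restrictions to $\Xi$ are irreducible and pairwise non-isomorphic. There are an open subgroup $H'$ with $\Xi\subset H'\subset H$ and a character $L$ of $H'$ of $\ell$-power order such that the representations $\tau_s\Def\Ind_{H'}^{\Pi}(\rho_s\otimes L)$ satisfy the following.
\begin{enumerate}
\item Each $\iota^{-1}\Theta_1(\tau_s)$ is an irreducible ample divisor of $A$.
\item If $m>g$, then $\bigcap_s\Theta_2(\tau_s^u)$ is finite for every $u$.
\item There is $n_0$ such that no $\Theta_2(\tau_s^u)$ contains a sum $S+S'$ with $\#S=\#S'=n_0$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemmas \ref{lem:B} and \ref{lem:exist}, we may shrink $H$ so that all $B(\rho_s^u)$ have theta divisors on both $X_{1,H}$ and $X_{2,H}$. Choose groups $\Lambda,\Lambda'$ of characters of $H$ which are general in both Jacobians and satisfy $\Lambda\cap\Lambda'=0$.

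Let $H_1$ be the common kernel of $\Lambda'[N']$, with $N'$ large. By Lemmas \ref{lem:ample} and \ref{lem:avoid}, there is a character $L_1$ of $H_1$ of $\ell$-power order such that, for $\kappa=\Ind_{H_1}^HL_1$, all $B((\rho_s\otimes\kappa)^u)$ have theta divisors with ample components on both curves. We may also impose the dense open condition that $hL_1-L_1$ is not a pullback from $J_{1,H}$ for any $h\in H\setminus H_1$. Then the $\kappa\otimes\beta$, $\beta\in\Lambda$, are irreducible and pairwise non-isomorphic representations of $H/\Xi$. By Clifford theory, the $\rho_s\otimes\kappa\otimes\beta$ are irreducible and pairwise non-isomorphic.

By Lemma \ref{lem:B}(1), Corollary \ref{cor:general} applies for each $u$ to the bundles $B((\rho_s\otimes\kappa)^u)$, with the homomorphisms $A\to J_{1,H}$ and $J_2\to J_{2,H}$. Let $H_2$ be the common kernel of $\Lambda[N]$, with $N$ large. By Lemma \ref{lem:avoid}, there is a character $L_2$ of $H_2$ of $\ell$-power order whose cyclotomic twists all lie in the finitely many open sets so obtained. Put $H'=H_1\cap H_2$ and $L=L_1\otimes L_2$. Since $H_1H_2=H$, we have $\kappa\otimes\Ind_{H_2}^HL_2=\Ind_{H'}^HL$, and the assertions follow.
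\end{proof}

\subsection{Fields of definition of torsion points}

\begin{lem}\label{lem:climb}
For all but finitely many primes $\lambda$, the subgroup $\Z_\lambda\subset\Gamma$ fixes $P\subset J_2(k_0)$ pointwise.
\end{lem}

\begin{proof}
Apply Proposition \ref{prop:twist} to the trivial representation. The resulting $\tau$ is fixed by both actions of $\Gamma$. So $Z\Def\iota^{-1}\Theta_1(\tau)$ and all $\Theta_2(\tau^u)$ are defined over $K$. Put $b=\dim A_0$ and $d=15b$. Let $\lambda\ge n_0$, let $\sigma$ generate $\Z_\lambda$, and set
\[
R\Def\{a\in A(K)\mid\sigma_2(\iota a)=\iota a\}.
\]
Let $\F_{Q_0}\subset\F_Q$ be consecutive large finite subfields of $K$, so that $Q=Q_0^\ell$. Suppose that $A(\F_{Q_0})\subset R$. The constants below are independent of $Q$ and $\lambda$.

Take $y\in A(\F_Q)\setminus R$. For every $z\in Z\cap(y+A(\F_{Q_0}))$, there is $u$ with $u\iota z\in\Theta_2(\tau^u)$ by \eqref{eq:transfer}. The exponent of $A(\F_Q)$ divides $\#A_0(\F_Q)$, so only $O(Q^b)$ values of $u$ are needed. For a fixed $u$, we have
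\[
\sigma_2^j(u\iota y)+u\iota(z-y)\in\Theta_2(\tau^u)\quad\text{for all }j .
\]
The orbit of $u\iota y$ has at least $\lambda\ge n_0$ elements. By Proposition \ref{prop:twist}(3), only $O(1)$ points $z$ correspond to this $u$. So the coset of $y$ contains $O(Q^b)$ points of $Z$. There are $O(Q^{d-d/\ell})$ cosets, and $d/\ell\ge b+2$. Therefore
\[
\#(Z(\F_Q)\setminus R)=O(Q^{d-2}).
\]

By the Lang--Weil estimate, $\#(Z(\F_Q)\cap R)\ge Q^{d-1}/2$ for large $Q$. The addition map $Z\times Z\to A$ is surjective, since $Z$ is ample. Outside a proper closed subset of $Z\times Z$, which has $O(Q^{2d-3})$ rational points, its fibers have dimension $d-2$ and contain $O(Q^{d-2})$ rational points. Hence there are constants $c,Q_1$ such that $R\cap A(\F_Q)$ has index at most $c$ in $A(\F_Q)$ whenever $Q_0\ge Q_1$.

For all but finitely many $\lambda$, the group $\Z_\lambda$ fixes the finite set $\iota A(\F_{Q_1})\subset J_2(k_0)$, and fixes all $\nu$-power torsion points of $J_2$ for every prime $\nu\le c$. For such $\lambda$ the index must be $1$. Induction on $Q$ gives $R=A(K)$.
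\end{proof}

\subsection{Fields of definition of coverings}

\begin{lem}\label{lem:normal}
Let $\mathfrak{G}\subset\Aut(\Pi)$ be a closed subgroup containing the inner automorphisms. If $\alpha\in\Aut(\Pi)$ preserves every $\mathfrak{G}$-stable open subgroup, then $\alpha\in\mathfrak{G}$.
\end{lem}

\begin{proof}
For an open normal subgroup $H$ and a prime $\nu\nmid p[\Pi:H]$, the Chevalley--Weil formula shows that $H^1(H,\F_\nu)$ contains the regular representation of $\Pi/H$. Let $H$ be open and characteristic, and put $G=\Pi/H$. Since $\mathfrak{G}$ is closed, it suffices to find $\gamma\in\mathfrak{G}$ which agrees with $\alpha$ on $G$.

We first show that $\alpha x\in\mathfrak{G}x$ for every character $x$ of $H$. Choose an open characteristic subgroup $H'\subset\ker x$ of $\Pi$ and a prime $\nu\ne p$ with $\nu\equiv1\bmod[\Pi:H']$. Regard the characters of $H/H'$ as having values in $\F_\nu^{\times}$. Each has a non-zero eigenspace in $H^1(H',\F_\nu)$. The sum of the eigenspaces for the characters in $\mathfrak{G}x$ is $\mathfrak{G}$-stable, and so is its common kernel. Hence $\alpha$ preserves this sum, and $\alpha x\in\mathfrak{G}x$.

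Now choose distinct primes $\nu_s\equiv1\bmod\#G$ different from $p$, one for each $s\in G$. Let $\zeta_s\in\F_{\nu_s}^{\times}$ have the same order as $s$. The element $\sum_j\zeta_s^{-j}s^j$ of the regular representation gives $x_s\in H^1(H,\F_{\nu_s})$ such that $s$ is the only element of $G$ multiplying $x_s$ by $\zeta_s$. The $x_s$ are the primary components of a single character of $H$. So there is $\gamma\in\mathfrak{G}$ such that $\gamma^{-1}\alpha$ fixes every $x_s$. It then fixes every $s$.
\end{proof}

\begin{prop}\label{prop:outer}
Suppose that $\sigma\in\Gamma$ fixes $P\subset J_2(k_0)$ pointwise. Then $\sigma_1^{g!}=\sigma_2^{g!}$ in $\Out(\Pi)$.
\end{prop}

\begin{proof}
Let $\Gamma_1=\{\gamma_1\mid\gamma\in\Gamma\}$, and let $I$ be a $\Gamma_1$-stable open normal subgroup of $\Pi$. We claim that the orbit of $I$ under $\sigma_2$ has at most $g$ elements. Suppose instead that the $\sigma_2^jI$, $0\le j\le g$, are distinct.

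The pointed covering $X_{1,I}$ is defined over $K$. Let $g'$ be its genus. For large $\F_Q\subset K$, the points of order prime to $p\ell[\Pi:I]$ form a subgroup of index $O((\log Q)^{2g'})$ in $J_{1,I}(\F_Q)$. Only $O(Q^{g'-1})$ rational points have non-trivial stabilizer in $\Pi/I$. So there is a character $x$ of $I$ which is fixed by $\Gamma_1$, has order prime to $\ell[\Pi:I]$, and has trivial stabilizer in $\Pi/I$. Put $H=I\Xi$ and $\rho=\Ind_I^Hx$. Then $\rho$ is irreducible and fixed by $\Gamma_1$. The group $\rho(H)/\rho(\Xi)$ is both an $\ell$-group and a quotient of $\rho(I)$, hence trivial. So $\rho|_\Xi$ is irreducible.

Note that $\sigma_2H=H$. We check that the $\sigma_2^j\rho$, $0\le j\le g$, have pairwise non-isomorphic restrictions to $\Xi$. Otherwise $\sigma_2^j\rho\simeq\rho\otimes\beta$ for some $0<j\le g$ and some character $\beta$ of $H/\Xi$. For $h\in I$, the scalar $\beta(h)$ is a power of $(\rho\otimes\beta)(h)$. But the scalars in the image of $\sigma_2^j\rho$ come from $\sigma_2^jI$, so they have order prime to $\ell$. Thus $\beta=1$. Since $I$ consists of the $h\in H$ for which $\rho(h)$ has order prime to $[\Pi:I]$, we get $\sigma_2^jI=I$, contrary to our assumption.

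Apply Proposition \ref{prop:twist} to these $g+1$ representations. We obtain representations $\sigma_2^j\tau$, $0\le j\le g$, where $\tau$ is fixed by $\Gamma_1$. The divisor $\iota^{-1}\Theta_1(\tau)$ is geometrically irreducible and defined over $K$. By Lang--Weil, it has infinitely many $K$-points. So $P\cap\Theta_1(\tau)$ contains points of unbounded order. By \eqref{eq:transfer}, $P\cap\Theta_2(\tau^u)$ is infinite for some $u$. Since $\sigma_2$ fixes $P$, this set lies in $\bigcap_j\Theta_2(\sigma_2^j\tau^u)$, which is finite. This contradiction proves the claim.

So $\sigma_2^{g!}$ preserves every such $I$. By Lemma \ref{lem:normal}, it equals $\gamma_1$ in $\Out(\Pi)$ for some $\gamma\in\Gamma$. Both Galois actions on $H^2(\Pi,\Z/N)$, $p\nmid N$, are given by the inverse of the cyclotomic character, and these characters are jointly faithful. Hence $\gamma=\sigma^{g!}$.
\end{proof}

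\begin{proof}[Proof of Theorem \ref{thm:galois}]
Let $\varphi\in\Gal(k_0/\F_q)$ be the Frobenius element. By Lemma \ref{lem:climb} and Proposition \ref{prop:outer}, for almost all $\lambda$ the two outer actions agree on an open subgroup of $\Z_\lambda$. The Galois images in the automorphism group of $V_\lambda\Def\Pi^{\ab}\otimes_{\widehat{\Z}}\Q_\lambda$ have open pro-$\lambda$ subgroups. So $\varphi_1^n=\varphi_2^n$ on $V_\lambda$ for some $n\ge1$. In other words, the identity of $V_\lambda$ has finite orbit under $f\mapsto\varphi_2f\varphi_1^{-1}$. By the choice of $q$, the only root of unity among the eigenvalues of this operator is $1$. Thus $\varphi_1=\varphi_2$ on $V_\lambda$.

It follows that all of $\Gamma$ fixes the $\lambda$-primary part of $P\subset J_2(k_0)$ for almost all $\lambda$. It also fixes the $\ell$-primary part. The finitely many remaining primary parts are finite. So an open subgroup of $\Gamma$ fixes $P$. By Proposition \ref{prop:outer} again, the two outer actions agree on an open subgroup of $\prod_{\lambda\ne\ell}\Z_\lambda$. We apply this to two different primes $\ell\in\{2,3,5\}\setminus\{p\}$. The two subgroups so obtained generate an open subgroup of $\widehat{\Z}$.
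\end{proof}

\section{Reconstruction of curves}\label{sec:main}

\subsection{Monotone isomorphisms}\label{sec:monotone}

Let $U_1,U_2$ be hyperbolic curves over $k_0$, and identify $\Pi(U_1)$ and $\Pi(U_2)$ with one group $\Pi$ through a monotone isomorphism $\phi$.

\begin{lem}\label{lem:type}
For every sufficiently small open subgroup $H\subset\Pi$, the curves $U_{1,H}$ and $U_{2,H}$ have the same type.
\end{lem}

\begin{proof}
For a curve of type $(g,n)$, the rank of $H^{\ab}$ is $[\Pi:H](2g-2+n)+e$, where $e=2$ if $n=0$ and $e=1$ otherwise. Let $(g_i,n_i)$ be the type of $U_{i,H}$, and take $H$ so small that $g_i\ge2$. The formula shows that $2g_1+n_1=2g_2+n_2$, and that $n_1=0$ if and only if $n_2=0$. So we may assume that $n_i>0$. By monotonicity and \eqref{eq:limit}, we have $g_1\ge g_2$.

Let $x$ be a non-trivial character of $H$, ramified at $r$ cusps of $U_{i,H}$. Consider \eqref{eq:kummer} for $\ker x$. The multiplicity of $x$ in the right hand term is $n_i-r$. Its multiplicity in the left hand term is at most $h^1(L)$ for a line bundle $L$ without sections and of degree at least $-r$. So the total is at most $g_i-1+n_i$. Equality holds if $x$ is unramified and all its cyclotomic twists are ordinary. Such an $x$ exists for $i=2$ by Lemma \ref{lem:avoid} applied to $\Theta_B\cup\{0\}$. Monotonicity for the sum of its cyclotomic twists gives $g_1+n_1\ge g_2+n_2$, that is, $g_1\le g_2$.
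\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Let $H$ be a sufficiently small open normal subgroup. By Lemma \ref{lem:type} and the Hurwitz formula, the same open subgroups of $H$ give \'etale coverings of $X_{1,H}$ and of $X_{2,H}$. So $\phi$ induces an isomorphism $\phi_H\colon\Pi(X_{1,H})\to\Pi(X_{2,H})$. For an \'etale Galois covering, the cusps form free orbits, whose number is the same on both sides. Hence $\phi_H$ is monotone by \eqref{eq:kummer}.

We check the hypotheses of Theorem \ref{thm:galois} for $\phi_H$. The sum of the cyclotomic twists of a representation $\rho$ has the form $W\otimes k_0$ with $W$ rational. If it is ordinary on $X_{2,H}$, then it is ordinary on $X_{1,H}$ by Lemma \ref{lem:B}(2). This gives (A). For (B), choose $r\ge15$ prime to $p$ and a prime $\ell\neq p$. The wreath product $(\Z/\ell)^r\rtimes\Z/r$ has two generators, so it is the group of an \'etale covering of any proper curve of genus at least $2$. For each coordinate of $(\Z/\ell)^r$, the non-trivial characters factoring through that coordinate cut out a non-zero abelian subvariety of the Jacobian of the covering. These $r$ subvarieties are conjugate, and their sum is direct up to isogeny. So (B) holds for this covering and for all coverings above it.

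By Theorem \ref{thm:galois}, $\phi_H$ extends to an isomorphism of geometrically pro-prime-to-$p$ fundamental groups over a finite field. By Theorem \ref{thm:ST}, it is induced by an isomorphism of schemes $f_H\colon X_{1,H}\to X_{2,H}$.

Such an isomorphism is determined by its effect on $\Pi(X_{1,H})^{\ab}$. Indeed, an automorphism acting trivially on this group fixes all roots of unity by the Weil pairing. So it is $k_0$-linear and acts trivially on the Jacobian, and hence it is the identity. Consequently $f_H$ is $\Pi/H$-equivariant. For $H'\subset H$, the isomorphism $f_{H'}$ then descends to $X_{1,H}$. The result agrees with $f_H$ on a subgroup of finite index of the torsion-free group $\Pi(X_{1,H})^{\ab}$, so it equals $f_H$.

We thus obtain a $\Pi$-equivariant isomorphism between the two towers. It preserves the cusps, since these are the points with non-trivial stabilizer. So it descends to an isomorphism $U_1\to U_2$ inducing $\phi$. Any isomorphism inducing $\phi$ lifts to such a system $(f_H)$, which proves uniqueness.
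\end{proof}

\subsection{Proofs of the main theorems}\label{sec:proofs}

\begin{cor}\label{cor:anyfield}
Let $U_1/k_0$ and $U_2/k$ be as in Theorem \ref{thm:main}. If there is a monotone isomorphism $\Pi(U_1)\to\Pi(U_2)$, then condition (a) holds.
\end{cor}

\begin{proof}
The curve $U_2$ is hyperbolic, since $\Pi(U_2)$ is not abelian. Spread it out, together with its compactification, to a family over an integral $k_0$-scheme $S$ of finite type. Let $s\in S$ be a closed point. Specialization gives an isomorphism $\Pi(U_2)\to\Pi(U_s)$, and the corresponding coverings have good reduction with the same sets of cusps \cite[Expos\'e XIII]{Gr71}. The reduction map on the $p$-torsion points of their Jacobians is surjective. By \eqref{eq:kummer}, the module $M[p]$ of $U_s$ is a quotient of that of $U_2$ (cf.\ \cite[Lemma 5.6]{Ot}). So the composite $\Pi(U_1)\to\Pi(U_s)$ is monotone.

By Theorem \ref{thm:key}, $U_s$ is one of the finitely many Galois conjugates of $U_1$. As this holds for all $s$, the morphism from $S$ to the coarse moduli space is constant. Hence $U_2\simeq U_s\times_{k_0}k$.
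\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \S\ref{sec:tame}, (a) implies (b) and (d), and (b) implies (c). A homomorphism as in (c) is a closed immersion on identity components. By \eqref{eq:structure}, it gives an equivariant surjection from the module $M[p]$ of $U_1$ onto that of $U_2$. So the associated isomorphism $\Pi(U_1)\to\Pi(U_2)$ is monotone. Condition (d) says that $m_{U_1}$ and $m_{U_2}$ agree on permutation modules. By Artin's induction theorem, they then agree on all rational modules. All the assertions now follow from Corollary \ref{cor:anyfield} and Theorem \ref{thm:key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hom}]
The image of $\psi$ corresponds to a tame covering of $U_2$ whose first Betti number is at most that of $U_1$. So this covering is trivial and $\psi$ is surjective. A surjection between isomorphic finitely generated profinite groups is bijective. Hence $\psi$ induces an isomorphism $\phi\colon\Pi(U_1)\to\Pi(U_2)$.

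Let $H$ be an open normal subgroup. Tame $\Z/p$-coverings are unramified, so $\psi$ gives an equivariant injection $H^1(X_{2,H},\F_p)\to H^1(X_{1,H},\F_p)$. Moreover, a surjection between tame fundamental groups of hyperbolic curves of the same type maps the set of cuspidal inertia subgroups onto the set of cuspidal inertia subgroups (cf.\ \cite[\S3]{HYZ}, \cite[Theorem 0.4]{Ya}). This gives an equivariant surjection $S_{1,H}\to S_{2,H}$. By \eqref{eq:kummer}, $\phi$ is monotone. So (a) holds by Corollary \ref{cor:anyfield}. In particular, the two tame fundamental groups are isomorphic, and therefore $\psi$ is bijective.

Now let $k=k_0$. Tame Galois coverings which correspond under $\psi$ have the same type \cite[Theorem 4.1]{Ta03}. The above argument and Theorem \ref{thm:key} apply to each such pair and give isomorphisms between them. As in the proof of Theorem \ref{thm:key}, these are equivariant and compatible. They define the unique isomorphism $U_1\to U_2$ inducing $\psi$.
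\end{proof}

\end{document}
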